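\documentclass[12pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\GB}{\mathcal{G}^{\rm B}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\varepsilon}

\title{\bf\Large Bosonic atoms at and beyond the ionization threshold}
\author{Claude}
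\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand the ground state energy of a bosonic atom to all orders in $1/Z$, uniformly in the electron number $N$. This includes the critical ratio $N/Z=t_c\approx1.21$, where the Hartree operator has no gap, and all larger ratios. We show that the nucleus binds exactly $\lfloor t_cZ+\nu_0+O(Z^{-1})\rfloor$ electrons, with $\nu_0$ given by the Hartree and Bogoliubov theories, and that the energy is convex in $N$ for large $Z$. Finally, the Bogoliubov variational energy is within $O(Z^{5/3})$ of the quantum energy for every $N$.
\end{abstract}

\tableofcontents

\section{Bogoliubov theory with a small gap}

This section develops perturbation theory around a quadratic Hamiltonian, in the spirit of \cite{BPS21}, with bounds that are polynomial in the inverse gap. The main results are stated in Section \ref{sec:intro}.

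\subsection{Quadratic Hamiltonians}

Let $\F$ be the bosonic Fock space over $\h=L^2(\R^3)$, with vacuum $|0\rangle$, second quantization $\dG$ and number operator $\N$. An operator is {\it real} if it commutes with complex conjugation. For a real self-adjoint Hilbert--Schmidt operator $k$ on $\h$ put $\bB(k)=\frac12\iint k(x,y)a_x^*a_y^*\,dxdy$. If $B$ is any of $\dG(k)$, $\bB(k)$, $\bB(k)^*$, then
\begin{equation}\label{eq:number}
\|B\Phi\|\le C\|k\|_\HS\|(\N+1)\Phi\|,\qquad |(\Phi,B\Phi)|\le C\|k\|_\HS(\Phi,(\N+1)\Phi).
\end{equation}
For a real self-adjoint operator $A\ge0$ we define
\[
\bH(A,k)=\dG(A+k)+\bB(k)+\bB(k)^*.
\]
As in \cite{Na11}, $\GB$ is the set of one-body density matrices $\gamma(x,y)=\rho(a_y^*a_x)$, $\alpha(x,y)=\rho(a_xa_y)$ of states $\rho$ with $\rho(\N)<\infty$. Each such pair belongs to a quasi-free state and satisfies $\alpha\alpha^*\le(1+\|\gamma\|)\gamma$. The expectation of $\bH(A,k)$ in $\rho$ is
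\[
q_{A,k}(\gamma,\alpha)=\Tr(A\gamma)+\re\iint k(x,y)[\gamma(x,y)+\alpha(x,y)]\,dxdy.
\]

\begin{lemma}[Spectral gap]\label{le:gap}
If $A\ge d>0$ and $k\ge0$, then
\begin{equation}\label{eq:Hlower}
\bH(A,k)\ge\tfrac12\dG(A)-d^{-1}\|k\|_\HS^2.
\end{equation}
The bottom $\lambda(A,k)\le0$ of its spectrum is a simple eigenvalue, and the remaining spectrum lies in $[\lambda(A,k)+d,\infty)$.
\end{lemma}

\begin{proof}
We use Theorems 1 and 2 of \cite{NNS16}, which state the following. Suppose that $h>0$, that $h^{-1/2}kh^{-1/2}$ has norm less than $1$, and that this operator and $kh^{-1/2}$ are Hilbert--Schmidt. Then $\dG(h)+\bB(k)+\bB(k)^*$ is unitarily equivalent to $\lambda+\dG(\xi)$, where $\lambda\ge-\frac12\|kh^{-1/2}\|_\HS^2$ and $\xi>0$. Moreover, there is a bounded $\mathcal V$ on $\h\oplus\h$ with
\[
\mathcal V\mathcal A\mathcal V^*=\xi\oplus\overline\xi,\quad \mathcal V^*\mathcal S\mathcal V=\mathcal V\mathcal S\mathcal V^*=\mathcal S,\quad\text{where }
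\mathcal A=\begin{pmatrix}h&k\\k&h\end{pmatrix},\ \mathcal S=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The choice $h=A/2+k$ gives \eqref{eq:Hlower}. For $h=A+k$ we have $\mathcal A\ge d$, so $\|(\mathcal A\mathcal S)^{-1}\|\le d^{-1}$. Since $\xi\oplus(-\overline\xi)=\mathcal V\mathcal A\mathcal S\mathcal V^{-1}$, we get $\xi\ge d$. The vacuum shows that $\lambda\le0$.
\end{proof}

The next lemma treats a zero mode. Its trial state comes from \cite{Na11}, and its proof is deferred to the Appendix.

\begin{lemma}[Zero mode]\label{le:zero}
Let $u\in\h$ be real and normalized, $P=|u\rangle\langle u|$ and $Q=1-P$. Let $h$ be real with $hu=0$ and $h\ge dQ$, $d>0$, and let $k\ge0$. Then
\[
\inf_{\GB}q_{h,k}=\lambda(h+P,QkQ)-\tfrac12(u,ku).
\]
Let $(\gamma',\alpha')$ belong to the ground state of $\bH(h+P,QkQ)$. For $\zeta>0$, the pair
\begin{equation}\label{eq:squeezed}
\gamma_\zeta=\zeta P+\gamma',\qquad\alpha_\zeta=-\sqrt{\zeta(\zeta+1)}\,P+\alpha'
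\end{equation}
lies in $\GB$, and $q_{h,k}(\gamma_\zeta,\alpha_\zeta)\le\inf q_{h,k}+(u,ku)/(8\zeta)$.
\end{lemma}

\subsection{Resolvent estimates}\label{sec:resolvent}

Our operators will depend on a large parameter $R\ge R_0\ge2$ and on a parameter $s$ in an interval $I_R=[0,s_R]\subset[0,2]$. Constants $c,C>0$ never depend on $s$ or $R$. A family $f(s,R)$ in a fixed Banach space is called {\it tame} if it is smooth in $s$ and, for each $j\ge0$,
\[
\sup_{s\in I_R}\|\partial_s^jf(s,R)\|\le R^{C_j}\quad\text{for all }R\ge R_0.
\]
For integers $m\ge0$, let $\X_m$ and $\Y_m$ be the subspaces of $\F$ defined by the norms
\[
\|\Phi\|_{\X_m}=\|(\N+1)^m\Phi\|,\qquad\|\Phi\|_{\Y_m}=\|(1+\dG(1-\Delta))\Phi\|_{\X_m}.
\]
We consider real self-adjoint families $A$ and $k$ with the following properties.
\begin{itemize}
\item[(A1)] $A+\Delta+|x|^{-1}$ is a tame family of bounded operators, of norm at most $C$. Moreover $A\ge c/R$, and $A\ge1/8$ if $s\le1/10$.
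\item[(A2)] $k\ge0$ is tame in the Hilbert--Schmidt norm, and $\|k\|_\HS\le C$.
\end{itemize}
Take a small constant $\tau_0\le1/10$ and a smooth function $\tau=\tau(s)$ such that $\tau=s$ for $s\ge\tau_0$ and $\max\{s,\tau_0/2\}\le\tau\le\tau_0$ for $s\le\tau_0$. On $\Y_0$ we define
\[
\bL_0=\dG(A+sk)+\tau\bB(k)+\tau^{-1}s^2\bB(k)^*.
\]
For $s\ge\tau_0$ this is $\bH(A,sk)$. The modification for small $s$ will make our expansions uniform down to $s=0$.

\begin{lemma}[Reduced resolvent]\label{le:resolvent}
If $\tau_0$ is small enough, then $\lambda_0=\lambda(A,sk)$ is an isolated, algebraically simple eigenvalue of $\bL_0$. Let $\Pi$ be its Riesz projection, and let $S(z)=(\bL_0-z)^{-1}(1-\Pi)$, continued analytically to $z=\lambda_0$.
\begin{itemize}
\item[(i)] We have $\|\Pi\|\le2$. If $s\le\tau_0$, then $\|\Pi-|0\rangle\langle0|\|\le1/2$.
\item[(ii)] $\lambda_0$ is tame, and $\Pi$ and $S(\lambda_0)$ are tame from $\X_m$ to $\Y_m$ for every $m$.
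\item[(iii)] For real $z\le\lambda_0+c/R$ we have $\|S(z)\|_{\X_m\to\Y_m}\le(R+|z|)^{C_m}$.
\end{itemize}
\end{lemma}

\begin{proof}
1. We first prove the claim about $\lambda_0$, statement (i), and the bound
\begin{equation}\label{eq:Sbound}
\|S(z)\|\le CR\quad\text{for }\re z\le\lambda_0+2d,\qquad d=c/R.
\end{equation}
For $s\ge\tau_0$ they follow from Lemma \ref{le:gap}. In this case we define $\bL_0$ by its form, and Step 2 will show that its domain is $\Y_0$.

Let $s\le\tau_0$. If $\re z\le1/16$ and $|z|\ge1/32$, then $\|(\N+1)(\dG(A)-z)^{-1}\|\le32$. By \eqref{eq:number} and the Neumann series, $(\bL_0-z)^{-1}$ exists for these $z$ and differs from $(\dG(A)-z)^{-1}$ by at most $C\tau_0$ in norm. Hence $\bL_0$ has exactly one spectral point in $\re z\le1/16$, with a rank-one Riesz projection satisfying (i). The maximum principle bounds $S(z)$ in the disc $|z|\le1/32$. The same reasoning applies to $\bH(A,sk)$. Since
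\[
\bH(A,sk)(s/\tau)^{\N/2}=(s/\tau)^{\N/2}\bL_0
\]
and the eigenvector of $\bL_0$ has a nonzero vacuum component, the two eigenvalues coincide.

2. Next we show that a solution of $(\bL_0-z)\Phi=F\in\X_m$ in the form domain of $\dG(A)$ satisfies
\begin{equation}\label{eq:regularity}
\|\Phi\|_{\Y_m}\le(R+|z|)^{C_m}(\|\Phi\|+\|F\|_{\X_m}).
\end{equation}
We have $\re\bL_0\ge cR^{-1}(\N+1)-CR$, by \eqref{eq:Hlower} if $s\ge\tau_0$ and by \eqref{eq:number} otherwise. Put $f(n)=(1+\min\{n,L\})^{m+1/2}$ and $f=f(\N)$. Since $|f(n+2)-f(n)|\le C_mf(n)/(n+1)$, the bound \eqref{eq:number} gives $\|[\bL_0,f]\Phi\|\le C_m\|f\Phi\|$ uniformly in $L$. Pairing the equation with $f^2\Phi$ and writing $y=\|(\N+1)^{1/2}f\Phi\|$, we get
\[
cR^{-1}y^2\le C_m(R+|z|)\|f\Phi\|^2+y\|F\|_{\X_m}.
\]
Now insert $\|f\Phi\|^2\le M^{2m+1}\|\Phi\|^2+M^{-1}y^2$, with $M$ a large multiple of $R(R+|z|)$, and let $L\to\infty$. This bounds $\|\Phi\|_{\X_{m+1}}$ by the right side of \eqref{eq:regularity}. The equation then gives the same bound for $\|\dG(A)\Phi\|_{\X_m}$.

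By Hardy's inequality, $1-\Delta\le C(A+C)$ and $(1-\Delta)^2\le C(A+C)^2$. Expanding the square in each particle sector, we find $\dG(1-\Delta)^2\le C\dG(A+C)^2$, and \eqref{eq:regularity} follows. The reverse inequalities also hold, so $\bL_0:\Y_m\to\X_m$ is bounded, and it is tame by (A1) and (A2).

3. By \eqref{eq:Hlower}, $|\lambda_0|\le CR$, and the ground state of $\bH(A,sk)$ has particle number expectation at most $CR^2$. Thus $\lambda_0$ is continuous in $s$ by the variational principle. By \eqref{eq:Sbound} and \eqref{eq:regularity}, on the circle $|z-\lambda_0|=d$ the map $\bL_0-z:\Y_m\to\X_m$ has an inverse of norm at most $R^{C_m}$. We have
\[
\Pi=\frac{-1}{2\pi i}\oint(\bL_0-z)^{-1}dz,\quad\lambda_0=\Tr(\bL_0\Pi),\quad S(\lambda_0)=\frac1{2\pi i}\oint\frac{(\bL_0-z)^{-1}}{z-\lambda_0}dz.
\]
Differentiating in $s$, with the contour locally fixed, proves (ii). Traces cause no difficulty, because the $j$-th derivative of a smooth rank-one family has rank at most $j+1$. Statement (iii) follows from \eqref{eq:Sbound} and \eqref{eq:regularity} with right side $(1-\Pi)F$.
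\end{proof}

\subsection{Perturbation series}

Let $\Phi_0$ be a unit vector in the range of $\Pi$.

\begin{lemma}[Approximate eigenvectors]\label{le:series}
Let $\bL_1,\dots,\bL_4$ be real and tame from $\Y_{m+2}$ to $\X_m$ for every $m$, with $(-1)^\N\bL_j(-1)^\N=(-1)^j\bL_j$. Put $\bL=\sum_{j=0}^4g^{j/2}\bL_j$ for $0<g\le1$. There are tame real functions $\lambda_1,\lambda_2,\dots$, independent of $g$, with the following property. For every $p\ge0$ there is $\Phi\in\bigcap_m\Y_m$ such that
\[
\|\Phi-\Phi_0\|\le R^{C_p}g^{1/2},\qquad\|(\bL-\Lambda_p)\Phi\|\le R^{C_p}g^{p+1},\qquad\Lambda_p:=\sum_{j=0}^pg^j\lambda_j.
\]
\end{lemma}

\begin{proof}
Put $\bL_j=0$ for $j>4$, $\Omega_0=\Pi$, $\beta_0=\lambda_0$, and use the Rayleigh--Schr\"odinger recursion
\[
\beta_j=\sum_{i=1}^j\Tr(\Pi\bL_i\Omega_{j-i}),\qquad\Omega_j=-S(\lambda_0)\sum_{i=1}^j(\bL_i-\beta_i)\Omega_{j-i}.
\]
Then $\Omega_j=\Omega_j\Pi$, $\Pi\Omega_j=0$ for $j\ge1$, and therefore $\sum_{i=0}^j(\bL_i-\beta_i)\Omega_{j-i}=0$. Since $\Pi=\Pi^{m+1}$ and $\Y_m\subset\X_{m+1}$, the projection $\Pi$ is tame from $\F$ to every $\Y_m$. By induction so is $\Omega_j$, and $\beta_j$ is tame. All these operators are real and $\Omega_j$ has parity $(-1)^j$. Hence $\beta_j$ is real and vanishes for odd $j$. We take $\lambda_j=\beta_{2j}$ and $\Phi=\sum_{j=0}^{2p+1}g^{j/2}\Omega_j\Phi_0$.
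\end{proof}

\section{Bosonic atoms}

\subsection{Introduction}\label{sec:intro}

Let $E(N,Z)$ be the bottom of the spectrum of
\[
H_{N,Z}=\sum_{i=1}^N\Big(-\Delta_i-\frac Z{|x_i|}\Big)+\sum_{1\le i<j\le N}\frac1{|x_i-x_j|}
\]
on the symmetric subspace of $L^2(\R^{3N})$, with $E(0,Z)=0$. The charge $Z>0$ need not be an integer. Three classical facts will be used. The symmetry condition does not affect $E(N,Z)$ \cite{LS10}. By the HVZ theorem $E(N,Z)\le E(N-1,Z)$, and a ground state exists if the inequality is strict. If a ground state exists, then $N<2Z+1$ \cite{Li84}. We write
\[
N_c(Z)=\max\{N\ge1:E(N,Z)<E(N-1,Z)\}.
\]

Put $w(x)=|x|^{-1}$, $T=-\Delta-w$, $D(f,f')=\frac12\int f\,(f'*w)$ and $D(f)=D(f,f)$. The Hartree energy is
\[
e(t)=\inf\{\E(\phi):\|\phi\|^2=t\},\qquad\E(\phi)=(\phi,T\phi)+D(|\phi|^2).
\]
By \cite{BBL81,Li81,BL83,Ba84}, $e$ is convex and $C^1$, and there is $t_c\in(1,2)$, numerically $1.21$, such that $e'<0$ on $[0,t_c)$ and $e'=0$ on $[t_c,\infty)$. For $0<t\le t_c$ there is a unique positive minimizer $\phi_t$, and
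\[
h_t:=T+\phi_t^2*w-e'(t)\ge0,\qquad h_t\phi_t=0.
\]
We set $\phi_0=0$, so that $h_0=T+1/4$. The Bogoliubov coefficient of \cite{Na11} is
\[
\mu(t)=\inf_{\GB}q_{h_t,K_t},\qquad K_t(x,y)=\frac{\phi_t(x)\phi_t(y)}{|x-y|},\qquad0\le t\le t_c.
\]
The Bogoliubov energy $E^{\rm B}(N,Z)$ is the infimum of the expectation of $\bigoplus_MH_{M,Z}$ over coherently shifted quasi-free states with mean particle number $N$.

Nam \cite[Theorem 2.2]{Na11} proved that $E^{\rm B}(tZ,Z)=Z^3e(t)+Z^2\mu(t)+o(Z^2)$ for fixed $t\in(0,t_c)$, and conjectured the same formula for $E(tZ,Z)$. The Bogoliubov correction to $E$ was then derived by Lewin, Nam, Serfaty and Solovej \cite{LNSS15}. Bo{\ss}mann, Petrat and Seiringer \cite[Remark 3.6]{BPS21} obtained all orders, and their expansion was applied to the ionization energy in \cite{BLMP24}. These results concern a fixed ratio $t<t_c$. They require a gap of $h_t$, and the gap closes at $t_c$ because $\sigma_{\rm ess}(h_t)=[-e'(t),\infty)$. For the threshold itself it is known that $N_c(Z)=t_cZ+o(Z)$ \cite{BL83,So90,Ba91}; see also the review \cite{Na22}.

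Our results hold for all $N$. Derivatives of $e$ and $\mu$ at $t_c$ are taken from the left.

\begin{theorem}[Quantum ground state energy]\label{thm:energy}
There are functions $e_j\in C^\infty([0,t_c])$, $j\ge0$, with $e_0=e$, $e_1=\mu$ and $e_0''>0$ on $[0,t_c]$, such that the following holds. Extend them smoothly to $\R$ in any way. Then for every $p\ge0$,
\[
E(N,Z)=\sum_{j=0}^pZ^{3-j}e_j\Big(\frac{\min\{N,N_c(Z)\}}Z\Big)+O(Z^{2-p})
\]
as $Z\to\infty$, uniformly in $N\ge1$.
\end{theorem}

\begin{theorem}[Convexity and maximal ionization]\label{thm:ionization}\mbox{}
\begin{itemize}
\item[(i)] For all sufficiently large $Z$, the function $N\mapsto E(N,Z)$ is convex on $\{0,1,2,\dots\}$. In particular, $E(N,Z)<E(N-1,Z)$ for every $1\le N\le N_c(Z)$.
\item[(ii)] There are real numbers $\nu_0,\nu_1,\dots$ such that for every $p\ge0$, as $Z\to\infty$,
\[
N_c(Z)=\Big\lfloor t_cZ+\sum_{j=0}^p\nu_jZ^{-j}+O(Z^{-p-1})\Big\rfloor,\qquad\nu_0=\frac12-\frac{\mu'(t_c)}{e''(t_c)}.
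\]
The same formula holds for the largest $N$ such that $H_{N,Z}$ has a ground state.
\end{itemize}
\end{theorem}

Since $e'(t_c)=0$, the two theorems imply that, uniformly in $N\ge0$,
\begin{equation}\label{eq:twoterm}
E(N,Z)=Z^3e(t)+Z^2\mu(t)+O(Z),\qquad t=\min\{N/Z,t_c\}.
\end{equation}

\begin{theorem}[Bogoliubov energy]\label{thm:bog}
For all sufficiently large $Z$ and all real $N>0$, with $t=\min\{N/Z,t_c\}$,
\[
-CZ\le E^{\rm B}(N,Z)-Z^3e(t)-Z^2\mu(t)\le CZ^{5/3}.
\]
If $N$ is an integer, then $0\le E^{\rm B}(N,Z)-E(N,Z)\le CZ^{5/3}$.
\end{theorem}

\begin{remark}\mbox{}
\begin{itemize}
\item[(i)] Beyond the threshold the third term oscillates. For $N\ge N_c(Z)$, Taylor expansion at $t_c$ in Theorem \ref{thm:energy}, together with Theorem \ref{thm:ionization}, gives
\begin{align*}
E(N,Z)&=Z^3e(t_c)+Z^2\mu(t_c)\\
&\quad+Z\Big[e_2(t_c)-\frac{\mu'(t_c)^2}{2e''(t_c)}+\frac{e''(t_c)}2\dist\big(t_cZ+\nu_0-\tfrac12,\mathbb Z\big)^2\Big]+O(1).
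\end{align*}
\item[(ii)] Convexity in $N$ is a well-known conjecture \cite{LS10,Na22}. It is the hypothesis under which $E\le E^{\rm B}$ is obtained in \cite[Section 2.5]{Na11}. It can fail for molecules with small fractional charges \cite{DLN24}. Our proof says nothing about small $Z$.
\item[(iii)] The bound $N_c(Z)=t_cZ+O(1)$ is the bosonic counterpart of the ionization conjecture $N_c\le Z+C$ for fermions. A proof of the latter is given in the recent preprint \cite{OA26}, which we do not use.
\end{itemize}
\end{remark}

The idea of the proof is as follows. Because $t_c>1$, a distant electron in a nearly critical atom feels a repulsive Coulomb tail. A barrier at distance $R$ therefore changes the energy only by a stretched exponential in $R$, while it opens a gap of at least $c/R$. Perturbation theory loses only powers of the gap, so we can take $R=Z^\eps$. For fixed $N$, the localizing effect of such a tail is known from \cite{Gr12,BFLS14,HJL19}.

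From now on $g=1/Z$. After scaling, $Z^{-2}H_{N,Z}$ becomes
\[
H_N=\sum_{i=1}^NT_i+g\sum_{i<j}w(x_i-x_j),\qquad E_N:=Z^{-2}E(N,Z).
\]
A superscript $R$, as in $H_N^R$, $E_N^R$, $\E^R$ and $e^R$, means that $T$ is replaced by
\[
T^R=T+1_{\{|x|>R\}}.
\]
Constants do not depend on $N$, $Z$, $s$ or $R$, and $O(R^{-\infty})$ means $O(R^{-n})$ for every $n$.

\subsection{Hartree theory with a barrier}

Completing the square gives, for $0\le t\le t_c$ and $\phi\in H^1(\R^3)$,
\begin{equation}\label{eq:square}
\E(\phi)-e(t)-e'(t)(\|\phi\|^2-t)=(\phi,h_t\phi)+D(|\phi|^2-\phi_t^2).
\end{equation}
We also use the Cauchy--Schwarz inequality in the form
\begin{equation}\label{eq:CS}
\Big|\int\chi f\Big|^2\le C\|\nabla\chi\|^2D(f).
\end{equation}
Comparing densities in the Coulomb norm is a standard tool in the ionization problem; see \cite{So90,Ba91}.

\begin{lemma}[Screening]\label{le:screening}
There are $\eta,r_0>0$ and $\delta\in(0,1)$ such that $\E(\phi)\le e(t_c)+\eta$ implies $(|\phi|^2*w)(x)\ge(1+\delta)/|x|$ for $|x|\ge r_0$.
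\end{lemma}

\begin{proof}
Choose a smooth $0\le\chi\le1$, supported in a ball $\{|x|\le r\}$, with $\int\chi\phi_{t_c}^2=1+3\delta>1$. By \eqref{eq:square}, $D(|\phi|^2-\phi_{t_c}^2)\le\eta$. Hence $\int\chi|\phi|^2\ge1+2\delta$ for small $\eta$, by \eqref{eq:CS}. The potential is then at least $(1+2\delta)/(|x|+r)$.
\end{proof}

The following estimate of Agmon type \cite{Ag82} is proved in the Appendix.

\begin{lemma}[Decay at threshold]\label{le:agmon}
Let $H$ be a Schr\"odinger operator with form domain $H^1(\R^{3N})$, and let $H\Psi=0$ with $\|\Psi\|=1$. If
\[
H\ge\delta_1(1+|x_N|)^{-1}-C_11_{\{|x_N|<r_1\}},\qquad\delta_1>0,
\]
then $\int_{|x_N|>r}|\Psi|^2\le Ce^{-c\sqrt r}$ for all $r>0$. Here $c$ and $C$ depend only on $\delta_1,C_1,r_1$.
\end{lemma}

To check the hypothesis we use $-\Delta-|x|^{-1}1_{\{|x|<r_1\}}\ge-1_{\{|x|<r_1\}}$, a consequence of Hardy's inequality. The lemma applies to $h_{t_c}$ by Lemma \ref{le:screening}, and to $h_t$ for $t<t_c$ because $e'(t)<0$. Thus for each fixed $t\le t_c$,
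\begin{equation}\label{eq:tail}
0\le e^R(t)-e(t)\le\int_{|x|>R}\phi_t^2=O(R^{-\infty}).
\end{equation}

\begin{lemma}[Hartree minimizers]\label{le:hartree}
Let $R$ be large and $s\in I_R:=[0,t_c+R^{-2}]$.
\begin{itemize}
\item[(i)] The functional $(u,T^Ru)+sD(|u|^2)$ has a unique positive minimizer $u$ with $\|u\|=1$. It satisfies $hu=0$, where $h=T^R+su^2*w-\kappa\ge0$ and $|\kappa|+\|u\|_{H^2}\le C$.
\item[(ii)] With $P=|u\rangle\langle u|$ and $Q=1-P$ we have $h\ge cR^{-1}Q$. If $s\le1/10$, then $h\ge Q/8$.
\item[(iii)] $u$ is tame in $H^2$, $\kappa$ is tame, and $(e^R)''=\kappa'\ge c$ on $I_R$.
\end{itemize}
\end{lemma}

\begin{proof}
1. The potential of $T^R-1$ vanishes at infinity. By weak lower semicontinuity, $(u,(T^R-1)u)+sD(|u|^2)$ has a minimizer $u\ge0$ on $\{\|u\|\le1\}$. The trial function $\phi_{t_c}/\sqrt{t_c}$ shows that the minimum is less than $-1$. If $\|u\|<1$, stationarity under $u\mapsto\theta u$ would make it equal to $\frac12(u,(T^R-1)u)\ge-5/8$. Hence $\|u\|=1$ and $(u,T^Ru)\le0$. This bounds $\|u\|_{H^1}$, and the Euler--Lagrange equation bounds $\kappa$ and $\|u\|_{H^2}$.

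By Harnack's inequality $u>0$, so $h\ge0$. As in \eqref{eq:square},
\begin{equation}\label{eq:squareR}
\E^R(\phi)-e^R(s)-\kappa(\|\phi\|^2-s)=(\phi,h\phi)+D(|\phi|^2-su^2).
\end{equation}
This gives uniqueness for $s>0$; for $s=0$ the problem is linear. It also gives
\begin{equation}\label{eq:tangent}
e^R(s')\ge e^R(s)+\kappa(s'-s)\quad\text{for all }s'\ge0.
\end{equation}

2. Put $\omega(x)=(1+|x|)^{-1}+R^{-1}$. We claim that there is a fixed ball $B$ such that
\begin{equation}\label{eq:barrier}
h\ge c\,\omega-C1_B.
\end{equation}
Using multiples of $\phi_{t_c}$ as trial functions, \eqref{eq:square} and \eqref{eq:tail} give
\begin{equation}\label{eq:flat}
e(t_c)\le e^R(s')\le e(t_c)+CR^{-4}\quad\text{for }t_c\le s'\le t_c+2R^{-2}.
\end{equation}
Since $e^R(s)\ge e(t_c)$, the choice $s'=t_c+2R^{-2}$ in \eqref{eq:tangent} yields $\kappa\le CR^{-2}$.

Suppose first that $e^R(s)\le e(t_c)+\eta$. Lemma \ref{le:screening} applies to $\sqrt s\,u$, so for $|x|\ge r_0$ the potential of $h$ is at least $\delta/|x|+1_{\{|x|>R\}}-CR^{-2}\ge\delta\omega/4$. In the opposite case $s<t_c$ by \eqref{eq:flat}, and \eqref{eq:tangent} with $s'=t_c$ gives $\kappa\le-\eta/4$. The potential is then at least $\eta/8$ for $|x|\ge8/\eta$. In both cases \eqref{eq:barrier} follows. By Lemma \ref{le:agmon},
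\begin{equation}\label{eq:udecay}
\int_{|x|>r}u^2\le Ce^{-c\sqrt r},\qquad\text{and hence}\qquad\int u^2/\omega\le C.
\end{equation}

3. The potential of $h$ is uniformly bounded in $L^2_{\rm loc}$, so Harnack's inequality gives $\sup_Bu\le C\inf_Bu$. If $v_0\in H^1$ and $\int_Bv_0/u=0$, the ground state representation and Poincar\'e's inequality yield
\[
(v_0,hv_0)\ge\int_Bu^2|\nabla(v_0/u)|^2\ge c\int_B|v_0|^2.
\]
With \eqref{eq:barrier} this gives $(v_0,\omega v_0)\le C(v_0,hv_0)$. Any $v\in H^1$ orthogonal to $u$ can be written as $v_0+bu$ with such a $v_0$. By \eqref{eq:udecay}, $|b|^2=|(u,v_0)|^2\le C(v_0,\omega v_0)$. Therefore
\begin{equation}\label{eq:weightedgap}
(v,\omega v)\le C(v,hv)\quad\text{for }v\perp u,
\end{equation}
and in particular $h\ge cR^{-1}Q$.

Let $u_{\rm H}$ be the normalized ground state of $T$. It satisfies $u_{\rm H}^2*w\le1/2$, so $(u_{\rm H},hu_{\rm H})\ge0$ gives $\kappa\le-1/4+s/2+O(R^{-\infty})$. Since $h\ge T-\kappa$, the second min-max value of $h$ is at least $-1/16-\kappa$. For $s\le1/10$ this is at least $1/8$.

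4. Let $K\ge0$ be the operator with kernel $u(x)w(x-y)u(y)$. By Hardy's inequality $\|K\|_\HS\le C$. The linearization of the equations $hu=0$, $\|u\|^2=1$ in the real variables $(u,\kappa)$ is
\[
H^2\times\R\to L^2\times\R,\qquad(v,b)\mapsto\big((h+2sK)v-bu,\;2(u,v)\big).
\]
Since $Q(h+2sK)Q\ge cR^{-1}Q$, it has an inverse of norm at most $CR$. The implicit function theorem gives a smooth local branch of solutions. Along this branch the second min-max value of $h$ stays positive. Hence $h\ge0$, and completing the square shows that the branch consists of the minimizers. The $j$-th derivative of $(u,\kappa)$ solves the linearized system with a right side that is a polynomial in lower derivatives. Tameness follows by induction, and $(e^R)'=\kappa$ by \eqref{eq:tangent}.

Write $\dot u=\partial_su\perp u$ and $\psi=u+2s\dot u$. Then $h\dot u+K\psi=\kappa'u$, and pairing with $\psi$ gives
\[
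\kappa'=2s(\dot u,h\dot u)+2D(u\psi).
\]
By \eqref{eq:udecay} there is a fixed $\chi\in C_c^\infty$ with $\int\chi u^2\ge1/2$. From \eqref{eq:CS} and \eqref{eq:weightedgap} we conclude that
\[
\frac12\le\int\chi u\psi-2s\int\chi u\dot u\le C\sqrt{\kappa'}.\qedhere
\]
\end{proof}

Letting $R\to\infty$ in (iii) and using \eqref{eq:tail}, we see that $e(s)-cs^2/2$ is convex on $[0,t_c]$. In particular,
\begin{equation}\label{eq:slope}
e'(s)\le-c(t_c-s)\quad\text{for }0\le s\le t_c.
\end{equation}

\subsection{Localization of ground states}

We denote by $\rho_\Psi$ the one-body density of $\Psi$, normalized to the particle number.

\begin{lemma}[Properties of quantum ground states]\label{le:localization}
Let $Z$ be large.
\begin{itemize}
\item[(i)] If $0\le N-1\le t_cZ-Z^{3/4}$, then $E_N<E_{N-1}$.
\item[(ii)] If $H_N$ has a ground state, then $N\le N_*:=\lfloor t_cZ+Z^{3/4}\rfloor$ and
\begin{equation}\label{eq:compare}
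0\le E_N^R-E_N\le CZe^{-c\sqrt R}\quad\text{for all }R>0.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
1. We begin with the argument of Benguria and Lieb \cite{BL83}. Let $M\le3Z$, let $\Phi$ be a normalized $M$-particle function with $(\Phi,H_M\Phi)\le E_M+1$, and put $\rho=g\rho_\Phi$. Product functions give $E_M\le Ze(gM)\le0$. Since $T\ge-\frac12\Delta-\frac12$, the kinetic energy of $\Phi$ is at most $CZ$. It is at least $\|\nabla\sqrt{\rho_\Phi}\|^2$ by the Hoffmann-Ostenhof inequality \cite{HO77}, so $\sqrt\rho$ is bounded in $H^1$. The Lieb--Oxford inequality \cite{LO81} bounds the expectation of $\sum_{i<j}w(x_i-x_j)$ from below by $D(\rho_\Phi)-1.68\int\rho_\Phi^{4/3}$. Thus
\begin{equation}\label{eq:leading}
\E(\sqrt\rho)\le e(gM)+Cg^{2/3}.
\end{equation}

2. Take $M=N-1$ and suppose that $s=gM\le t_c$. By \eqref{eq:square} and \eqref{eq:leading}, $D(\rho-\phi_s^2)\le Cg^{2/3}$. Let $v$ be the normalized positive zero mode of $h_s$. It is bounded in $H^1$, because $(v,Tv)\le0$. The function $\Phi\otimes v$ has energy
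\[
(\Phi,H_{N-1}\Phi)+e'(s)+2D(\rho-\phi_s^2,v^2).
\]
Optimizing over $\Phi$ gives
\begin{equation}\label{eq:ionization}
E_N-E_{N-1}\le e'(s)+Cg^{1/3},
\end{equation}
and (i) follows from \eqref{eq:slope}.

3. Let $\Psi$ be a ground state of $H_N$, so that $N<2Z+1$. Following \cite{HO77,Li84}, we separate one electron:
\[
H_N-E_N=T_N+M(x_N),\qquad M(x)=H_{N-1}-E_N+g\sum_{j<N}w(x-x_j)\ge0.
\]
We claim that $M(x)\ge(1+\delta)/|x|$ outside a fixed ball. Fix $t_1<t_c$ with $e(t_1)\le e(t_c)+\eta/2$. If $g(N-1)\le t_1$, then $M(x)\ge E_{N-1}-E_N\ge c$ by \eqref{eq:ionization}. Otherwise, take any normalized $(N-1)$-particle function $\Phi$. If its energy exceeds $E_{N-1}+1$, then $(\Phi,M(x)\Phi)\ge1$. If not, then \eqref{eq:leading} and Lemma \ref{le:screening} give
\[
(\Phi,M(x)\Phi)\ge(\rho*w)(x)\ge(1+\delta)/|x|\quad\text{for }|x|\ge r_0.
\]
This proves the claim. Lemma \ref{le:agmon} now applies to $H_N-E_N$, and by symmetry
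\[
\int_{|x|>r}\rho_\Psi\le CZe^{-c\sqrt r}.
\]
Using $\Psi$ as a trial function for $H_N^R$ gives \eqref{eq:compare}.

4. If $gN\ge t_c$, then $D(g\rho_\Psi-\phi_{t_c}^2)\le Cg^{2/3}$ by \eqref{eq:square} and \eqref{eq:leading}. Take a cutoff $0\le\chi\le1$ that equals $1$ for $|x|\le r$ and has $\|\nabla\chi\|^2\le Cr$. By \eqref{eq:CS},
\[
gN\le t_c+Cr^{1/2}g^{1/3}+Ce^{-c\sqrt r}.
\]
The choice $r=Z^{1/12}$ gives $N\le N_*$.
\end{proof}

\subsection{Ground state energy with a barrier}

In this subsection $Z\ge1$, $R$ is large, and $s=g(N-1)\in I_R$. We use $u,\kappa,h,P,Q,K$ from Lemma \ref{le:hartree} and its proof. The function $\bar e(s)=\kappa-sD(u^2)$ is tame, and $e^R(s)=s\bar e(s)$. As in \cite{BPS21}, we write
\[
G:=H_N^R-N\bar e(s)=\sum_ih_i+g\sum_{i<j}W(x_i,x_j),
\]
with the centered interaction
\[
W(x,y)=w(x-y)-(u^2*w)(x)-(u^2*w)(y)+\int u^2(u^2*w).
\]
It satisfies $\int W(x,y)u(y)^2dy=0$. Put $a_0=a(u)$ and $\N_+=\sum_iQ_i$.

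\begin{lemma}[Condensation]\label{le:condensation}
We have $G\ge cR^{-1}\N_+-CR^2$.
\end{lemma}

\begin{proof}
Write $w=w'+w''$ with $w''(x)=e^{-|x|/\ell}/|x|$ and $\ell\le1$, and define $W'$, $W''$, $K''$ accordingly. We treat $w'$ by positive definiteness, as in \cite{GS13}, and $w''$ by pointwise positivity, as in \cite{NNRT22}.

The function $w'$ is positive definite and $0\le w'\le1/\ell$. Hence $W'$ is a positive semi-definite kernel with $W'(x,x)\le2/\ell$, and $g\sum_{i<j}W'(x_i,x_j)\ge-C/\ell$.

Next, $W''\ge-2\|u^2*w''\|_\infty\ge-C\ell^2$. Put $P_{12}=P\otimes P$. Since $P_{12}W''P_{12}=0$ and $1-P_{12}\le Q_1+Q_2$, we have
\[
W''\ge W''P_{12}+P_{12}W''-C\ell^2(Q_1+Q_2).
\]
The sum of $W''P_{12}$ over all pairs is $\bB(QK''Q)a_0^2$. Moreover $\|K''\|_\HS\le\|u\|_\infty\|w''\|_2\le C\ell^{1/2}$. Applying \eqref{eq:number} in each sector of $\N_+$ and using $gN\le3$, we get
\[
G\ge cR^{-1}\N_+-C\ell^{1/2}(\N_++1)-C/\ell.
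\]
It remains to take $\ell$ equal to a small multiple of $R^{-2}$.
\end{proof}

\begin{lemma}[Expansion with a barrier]\label{le:expansion}
There are tame functions $b_j^R$ on $I_R$ such that for every $p\ge0$,
\[
\Big|E_N^R-\sum_{j=0}^pZ^{1-j}b_j^R(s)\Big|\le R^{C_p}Z^{-p}.
\]
Moreover $b_0^R=e^R$ and $b_1^R=\bar e+\lambda(h+P,sQKQ)$.
\end{lemma}

\begin{proof}
{\bf Transformation to Fock space.} By Lemma \ref{le:hartree} and Hardy's inequality, $A=h+P$ and $k=QKQ$ satisfy (A1) and (A2). We use the notation of Section \ref{sec:resolvent} for this pair.

Complete $u_0=u$ to a real orthonormal basis of $\h$ with elements in $H^2$, and put $W_{ijlm}=(u_i\otimes u_j,Wu_l\otimes u_m)$. These numbers vanish if $i=l=0$ or $j=m=0$. Therefore
\[
G=\dG(h)+g\Big[\dG(k)a_0^*a_0+\big(\bB(k)a_0^2+\bK_3a_0+\text{h.c.}\big)+\bK_4\Big],
\]
where
\[
\bK_3=\sum_{i,j,l\ge1}W_{ijl0}\,a_i^*a_j^*a_l,\qquad\bK_4=\frac12\sum_{i,j,l,m\ge1}W_{ijlm}\,a_i^*a_j^*a_la_m.
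\]
These are the second quantizations of $f\mapsto Q^{\otimes2}W(Qf\otimes u)$ and of $Q^{\otimes2}WQ^{\otimes2}$. By Hardy's inequality, the first map is tame from $L^2(\R^3)$ to $L^2(\R^6)$ and the second from $H^1(\R^6)$ to $L^2(\R^6)$. On the $n$-particle sector, second quantization costs at most a factor $C(n+1)^2$. Hence $\bK_3$, $\bK_3^*$ and $\bK_4$ are tame from $\Y_{m+2}$ to $\X_m$. For $\bK_3$ and $\bK_3^*$ the domain $\X_{m+2}$ suffices.

We identify $\F$ with $\F(\mathbb Cu)\otimes\F(Q\h)$ and let $\Phi^{(n)}$ be the $n$-particle component of $\Phi\in\F$. Define a map from $\F$ to the $N$-particle space by
\[
\bJ\Phi=\sum_{n=0}^Nc_n\,u^{\otimes(N-n)}\otimes Q^{\otimes n}\Phi^{(n)},\qquad c_n=\prod_{j=0}^{n-1}\Big(\frac{N-j}{\tau Z}\Big)^{1/2}.
\]
With $c_n=1$ this would be the inverse of the excitation map of \cite{LNSS15}. The weights remove all square roots of operators, as in Dyson's representation of spins \cite{Dy56}. Indeed, the relation $c_n\sqrt{N-n}=\sqrt{\tau Z}\,c_{n+1}$ gives
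\begin{align*}
\bK_3a_0\bJ&=(\tau Z)^{1/2}\bJ\bK_3,&\bK_3^*a_0^*\bJ&=(\tau Z)^{-1/2}\bJ(N-\N)\bK_3^*,\\
\bB(k)a_0^2\bJ&=\tau Z\,\bJ\bB(k),&\bB(k)^*a_0^{*2}\bJ&=(\tau Z)^{-1}\bJ(N-\N)(N-\N-1)\bB(k)^*.
\end{align*}
Components with more than $N$ particles contribute nothing to either side. Since $gN=s+g$, we obtain the exact identity $G\bJ=\bJ\bL$ on $\Y_2$, where
\begin{align*}
\bL&=\dG(A)+(s+g-g\N)\dG(k)+\tau\bB(k)+\tau^{-1}(s+g-g\N)(s-g\N)\bB(k)^*\\
&\quad+\sqrt{g\tau}\,\bK_3+\sqrt{g/\tau}\,(s+g-g\N)\bK_3^*+g\bK_4.
\end{align*}
Because $\tau\ge\tau_0/2$ and $\Y_{m+2}\subset\X_{m+3}$, this operator satisfies the hypotheses of Lemma \ref{le:series}. Let $\Phi$ and $\Lambda_p$ be given by that lemma, and put $z=\inf\sigma(G)$. We shall prove that
\begin{equation}\label{eq:goal}
|z-\Lambda_p|\le R^{C_p}g^{p+1}.
\end{equation}
Since $N\bar e=Ze^R+\bar e$, this gives the lemma with $b_j^R=\lambda_{j-1}$ for $j\ge2$.

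Lemma \ref{le:condensation} and the trial function $u^{\otimes N}$ show that $-CR^2\le z\le0$. Hence \eqref{eq:goal} is trivial if $Z$ is bounded by a power of $R$, and we may assume that $Z$ exceeds any prescribed power of $R$ depending on $p$. In particular,
\begin{equation}\label{eq:weights}
c_0=1,\qquad\sqrt2\ge c_1\ge c_2\ge\dots\ge c_N>0,\qquad\|\bJ\|\le\sqrt2.
\end{equation}

{\bf Upper bound.} We check that $\|\bJ\Phi_0\|\ge1/2$. If $s\le\tau_0$, this follows from $c_0=1$ and Lemma \ref{le:resolvent}(i). If $s\ge\tau_0$, then $\Phi_0$ is the ground state of $\bH(A,sk)$. The mode $u$ decouples in this Hamiltonian, so $\Phi_0\in\F(Q\h)$. Moreover $\tau Z=N-1$, so $c_n^2\ge1-n^2/(N-1)$ for all $n$, where $c_n=0$ for $n>N$. Thus $\|\bJ\Phi_0\|^2\ge1-R^Cg\ge1/4$.

Consequently $\|\bJ\Phi\|\ge1/4$, while $\|(G-\Lambda_p)\bJ\Phi\|\le R^{C_p}g^{p+1}$. By the spectral theorem,
\begin{equation}\label{eq:upper}
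z\le\Lambda_p+R^{C_p}g^{p+1}\le\lambda_0+c/R,
\end{equation}
with $c$ as in Lemma \ref{le:resolvent}(iii).

{\bf Lower bound.} By the HVZ theorem, the essential spectrum of $H_N^R$ starts at $E_{N-1}^R+1$. Adding a particle in $u_{\rm H}$ shows that $E_N^R\le E_{N-1}^R+(u_{\rm H},T^Ru_{\rm H})+s/2<E_{N-1}^R+1$. So $G$ has a normalized ground state $\Psi$. The vector $\Xi=\bJ^*\Psi$ is nonzero and satisfies
\begin{equation}\label{eq:dual}
(\Xi,(\bL-z)\Phi')=0\quad\text{for all }\Phi'\in\Y_2.
\end{equation}
We claim that $|(\Xi,\Phi_0)|\ge\|\Xi\|/8$.

By Lemma \ref{le:condensation} there is an integer $M\le CR^3$ with $\|1_{\{\N_+\le M\}}\Psi\|^2\ge1/2$. Put $F=1_{\{\N\le M\}}\Xi$. Since $\|\Xi^{(n)}\|=c_n\|1_{\{\N_+=n\}}\Psi\|$, the inequalities \eqref{eq:weights} give $\|\Xi-F\|^2\le c_{M+1}^2/2\le2\|F\|^2$. Thus
\[
(\Xi,F)=\|F\|^2\ge\|\Xi\|^2/3.
\]
By \eqref{eq:upper} and Lemma \ref{le:resolvent}(iii), the vector $\Phi'=S(z)F$ satisfies $\|\Phi'\|_{\Y_2}\le R^C\|\Xi\|$. Inserting it into \eqref{eq:dual}, we find
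\[
|(\Xi,(1-\Pi)F)|=|(\Xi,(\bL-\bL_0)\Phi')|\le R^Cg^{1/2}\|\Xi\|^2.
\]
Hence $|(\Xi,\Pi F)|\ge\|\Xi\|^2/4$. The claim follows, since $\Pi F$ is a multiple of $\Phi_0$ of norm at most $2\|\Xi\|$.

We now have $|(\Xi,\Phi)|\ge\|\Xi\|/16$. On the other hand, \eqref{eq:dual} gives
\[
|z-\Lambda_p|\,|(\Xi,\Phi)|=|(\Xi,(\bL-\Lambda_p)\Phi)|\le R^{C_p}g^{p+1}\|\Xi\|.
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Convexity of the energy}

\begin{proof}[Proof of Theorem \ref{thm:ionization}(i)]
1. Let $R=Z^\eps$, where $\eps\in(0,1/8]$ is any sufficiently small constant, and let $Z$ be large. For $1\le N\le N_*+1$ we have $g(N-1)\le t_c+Z^{-1/4}$, so $g(N-1)\in I_R$. Put $d_N=E_N^R-E_{N-1}^R$. Lemma \ref{le:expansion} with $p=2$ and Lemma \ref{le:hartree}(iii) give
\begin{equation}\label{eq:second}
d_{N+1}-d_N\ge g\min_{I_R}(e^R)''-R^Cg^2\ge cg\quad\text{for }2\le N\le N_*.
\end{equation}

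2. Let $\vartheta=CZe^{-c\sqrt R}$ be the error in \eqref{eq:compare}. It decays faster than any power of $Z$. For $2\le N\le N_*+1$ we claim that
\begin{align}
H_N\text{ has a ground state}\quad&\Longrightarrow\quad d_N\le\vartheta,\label{eq:necessary}\\
d_N<-\vartheta\quad&\Longrightarrow\quad E_N<E_{N-1}.\label{eq:sufficient}
\end{align}
The first implication follows from $E_N^R\le E_N+\vartheta\le E_{N-1}^R+\vartheta$. For the second, let $M$ be the largest integer in $[1,N-1]$ with $E_M<E_{M-1}$; it exists since $E_1<0$. Then $E_{N-1}=E_M$ and $H_M$ has a ground state. By \eqref{eq:second}, $d_j<0$ for $2\le j\le N$. Therefore
\[
E_{N-1}\ge E_M^R-\vartheta\ge E_{N-1}^R-\vartheta>E_N^R\ge E_N.
\]

3. We have $N_c\le N_*$ and $d_{N_c}\le\vartheta$. By \eqref{eq:second}, $d_N\le\vartheta-cg<-\vartheta$ for $2\le N<N_c$. Hence $H_N$ has a ground state for every $1\le N\le N_c$, and \eqref{eq:compare} applies to all these $N$. It follows that
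\[
E_{N+1}-2E_N+E_{N-1}\ge cg-2\vartheta>0\quad\text{for }2\le N<N_c.
\]
For $N\ge N_c$ the second difference is nonnegative because $E_{N+1}=E_N\le E_{N-1}$. For $N=1$ it is nonnegative because $w\ge0$.
\end{proof}

\subsection{Quantum energy and maximal ionization}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
1. We first show that the coefficients $b_j^R$ converge. For $R\le R'\le2R$ put $f_j=b_j^R-b_j^{R'}$ on $[0,t_c]$. Fix a large number $a$ and take $Z=R^a$. By Lemmas \ref{le:localization} and \ref{le:expansion},
\[
\Big|\sum_{j=0}^pZ^{1-j}f_j(s)\Big|\le R^{C_p}Z^{-p}+CZe^{-c\sqrt R}
\]
for all $s\in[0,t_c-Z^{-1/4}]$ with $sZ\in\mathbb Z$. Suppose that $\|f_j\|_\infty=O(R^{-\infty})$ for $j<p$. Then $|f_p(s)|\le R^{C_p}Z^{-1}+O(R^{-\infty})$ at these points. Every point of $[0,t_c]$ is within $2Z^{-1/4}$ of one of them, and $\|f_p'\|_\infty\le R^{C_p}$. Hence
\[
\|f_p\|_\infty\le R^{C_p-a/4}+O(R^{-\infty}),
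\]
with $C_p$ independent of $a$. By induction, $\|f_j\|_\infty=O(R^{-\infty})$ for all $j$.

Tameness and the interpolation inequality $\|f\|_{C^m}^2\le C_m\|f\|_\infty\|f\|_{C^{2m}}$ give the same bound for all derivatives. Summing over dyadic values of $R$, we obtain $b_j\in C^\infty([0,t_c])$ with
\begin{equation}\label{eq:limit}
\|b_j^R-b_j\|_{C^m([0,t_c])}=O(R^{-\infty})\quad\text{for all }j,m.
\end{equation}
By \eqref{eq:tail} and Lemma \ref{le:hartree}(iii), $b_0=e$ and $b_0''\ge c$ on $[0,t_c]$.

2. Extend the $b_j$ smoothly to $\R$ and fix $p$. Let $R=Z^\eps$, $1\le N\le N_*+1$ and $s=g(N-1)\le t_c+Z^{-1/4}$. For $j\le p+1$ we have
\[
|b_j^R(s)-b_j(s)|\le O(R^{-\infty})+R^{C_p}Z^{-p-2}.
\]
For $s\le t_c$ this is \eqref{eq:limit}. For $s>t_c$ it follows from \eqref{eq:limit} and Taylor's formula at $t_c$, with remainder of order $4(p+2)$. Choose $\eps$ so small that $R^{C_p}\le Z$, both here and in Lemma \ref{le:expansion} at order $p+1$. Then $E_N^R=\sum_{j\le p}Z^{1-j}b_j(s)+O(Z^{-p})$. Expanding $b_j(gN-g)$ around $gN$, we get
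\begin{equation}\label{eq:final}
E_N^R=\sum_{j=0}^pZ^{1-j}e_j(gN)+O(Z^{-p}),\qquad e_j:=\sum_{i=0}^j\frac{(-1)^i}{i!}b_{j-i}^{(i)},
\end{equation}
uniformly for $1\le N\le N_*+1$. Two smooth extensions of $e_j|_{[0,t_c]}$ agree to infinite order at $t_c$, so \eqref{eq:final} holds for any of them. We have shown that \eqref{eq:compare} applies for all $N\le N_c$, and $E_N=E_{N_c}$ for $N\ge N_c$. This proves the expansion.

3. It remains to show that $e_1=\mu$. Fix $t\in[0,t_c]$ and take $s=t$ in Lemma \ref{le:hartree}. Since $\bar e-\kappa=-\frac t2(u,Ku)$, Lemma \ref{le:zero} and \eqref{eq:limit} give
\begin{equation}\label{eq:muR}
\inf_{\GB}q_{h,tK}=b_1^R(t)-(b_0^R)'(t)=e_1(t)+O(R^{-\infty}),
\end{equation}
uniformly in $t$. In particular $e_1(0)=0=\mu(0)$.

Let $t>0$. From \eqref{eq:squareR} with $\phi=\phi_t$ and from \eqref{eq:tail} we get $(\phi_t,h\phi_t)=O(R^{-\infty})$. Since $h\ge cR^{-1}Q$ and both $u$ and $\phi_t$ are positive, $\|\phi_t-\sqrt t\,u\|=O(R^{-\infty})$. By Hardy's inequality, $\|(\phi_t^2-tu^2)*w\|_\infty$ and $\|K_t-tK\|_\HS$ are also $O(R^{-\infty})$. So is $\kappa-e'(t)$, by \eqref{eq:limit}. Hence for $(\gamma,\alpha)\in\GB$ of finite kinetic energy,
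\begin{equation}\label{eq:qq}
q_{h,tK}(\gamma,\alpha)=q_{h_t,K_t}(\gamma,\alpha)+\int_{|x|>R}\rho_\gamma+O(R^{-\infty})(1+\Tr\gamma).
\end{equation}
Letting $R\to\infty$ with $(\gamma,\alpha)$ fixed gives $e_1(t)\le\mu(t)$.

For the converse we use the pair \eqref{eq:squeezed} associated with $(h,tK)$. By \eqref{eq:Hlower} and $1-\Delta\le CR(h+P)$,
\begin{equation}\label{eq:gammaprime}
\Tr((1-\Delta)\gamma')\le R^C\quad\text{uniformly in }t.
\end{equation}
Taking $\zeta=R$, we obtain $\mu(t)\le e_1(t)+O(R^{-1})$ from Lemma \ref{le:zero}, \eqref{eq:muR} and \eqref{eq:qq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ionization}(ii)]
We use \eqref{eq:final} at order $p+2$, with the corresponding $R=Z^\eps$. For $2\le N\le N_*+1$ it gives
\[
d_N=\Theta(gN,g)+O(g^{p+2}),\qquad\Theta(t,g)=\sum_{j=0}^{p+2}g^j\int_0^1e_j'(t-\theta g)\,d\theta.
\]
The function $\Theta$ is smooth. At $(t_c,0)$ we have
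\[
\Theta=0,\qquad\partial_t\Theta=e''(t_c)>0,\qquad\partial_g\Theta=\mu'(t_c)-\tfrac12e''(t_c).
\]
By the implicit function theorem, its zeros near this point form a smooth curve $t_*(g)=t_c+\nu_0g+\nu_1g^2+\cdots$, with $\nu_0$ as stated. The coefficients $\nu_0,\dots,\nu_p$ do not change when $p$ is increased.

Let $N'\ge N_c$ be the largest $N$ such that $H_N$ has a ground state. By Lemma \ref{le:localization}, $gN_c$ and $gN'$ tend to $t_c$. By \eqref{eq:necessary} and \eqref{eq:sufficient}, $d_{N'}\le\vartheta$ and $d_{N_c+1}\ge-\vartheta$. Since $\partial_t\Theta\ge c$ near $(t_c,0)$, we conclude that
\[
Zt_*(g)-1-C_pg^{p+1}\le N_c\le N'\le Zt_*(g)+C_pg^{p+1}.
\]
This is the asserted formula for both $N_c$ and $N'$.
\end{proof}

\subsection{Comparison to Bogoliubov energy}

\begin{proof}[Proof of Theorem \ref{thm:bog}]
{\bf Lower bound.} A state with particle number distribution $(\pi_M)$ has energy at least $\sum_M\pi_ME(M,Z)$. By Theorem \ref{thm:ionization}(i) and Jensen's inequality, $E^{\rm B}(N,Z)$ is bounded below by the piecewise linear interpolation of $E(\cdot,Z)$ at $N$. In particular $E^{\rm B}\ge E$ at the integers. The lower bound for real $N$ follows from \eqref{eq:twoterm}, because $e$ is convex on $[0,\infty)$ and $\mu(\min\{\cdot,t_c\})$ is Lipschitz.

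{\bf Upper bound.} The energy $E^{\rm B}(N,Z)$ is nonincreasing in $N$ \cite[Lemma 2.4]{Na11}, since extra mass can be sent to infinity. So we may assume that $t=gN\le t_c$. If $N\le Z^{2/3}$, a coherent state gives $E^{\rm B}\le Z^3e(t)$. This suffices, because $|\mu(t)|\le Ct\le CZ^{-1/3}$.

Let $N\ge Z^{2/3}$, $R=Z^\eps$ and $\zeta=Z^{1/3}$, and take $s=t$ in Lemma \ref{le:hartree}. Let $(\gamma,\alpha)$ be the pair \eqref{eq:squeezed} associated with $(h,tK)$, and put $n'=\Tr\gamma'$. We shift the corresponding quasi-free state by $\phi=\sqrt{N-\zeta-n'}\,u$, which is possible for small $\eps$ by \eqref{eq:gammaprime}. The resulting state has one-body density matrix $\widetilde\gamma=(N-n')P+\gamma'$. By Wick's theorem, its energy divided by $Z^2$ is
\[
\Tr(T\widetilde\gamma)+gD(\rho_{\widetilde\gamma})+\frac g2\iint\frac{|\gamma(x,y)|^2+|\alpha(x,y)|^2}{|x-y|}+g\|\phi\|^2\re\iint K(x,y)(\gamma+\alpha)(x,y).
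\]
Using $T\le T^R$ and completing the square as in \eqref{eq:squareR}, we bound the first two terms by
\[
Ze^R(t)+\Tr(h\gamma)+gD(\rho_{\gamma'}-n'u^2).
\]
By \eqref{eq:gammaprime}, the last summand is at most $gR^C$. By \eqref{eq:gammaprime} and $\alpha'\alpha'^*\le(1+n')\gamma'$, the kernels of $\gamma'$ and $\alpha'$ have $H^1$ norms at most $R^C$. Hence the third term is at most $Cg\zeta^2+gR^C$. In the fourth term $g\|\phi\|^2=t-g(\zeta+n')$, and the integral is bounded by $R^C$ because $|\zeta-\sqrt{\zeta(\zeta+1)}|\le1/2$. Altogether,
\begin{align*}
Z^{-2}E^{\rm B}(N,Z)&\le Ze^R(t)+q_{h,tK}(\gamma,\alpha)+Cg\zeta^2+g\zeta R^C\\
&\le Ze(t)+\mu(t)+C\zeta^{-1}+Cg\zeta^2+g\zeta R^C+O(R^{-\infty}),
\end{align*}
by Lemma \ref{le:zero}, \eqref{eq:limit} and \eqref{eq:muR}. If $\eps$ is so small that $R^C\le\zeta$, the error is $O(Z^{-1/3})$. The bound on $E^{\rm B}-E$ now follows from \eqref{eq:twoterm}.
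\end{proof}

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\begin{proof}[Proof of Lemma \ref{le:zero}]
Let $\bH_+$ be the restriction of $\bH(h+P,QkQ)$ to $\F(Q\h)$. The mode $u$ decouples and has positive energy. Hence the ground state lies in $\F(Q\h)$, and $\lambda:=\lambda(h+P,QkQ)$ is the lowest eigenvalue of $\bH_+$. The pair \eqref{eq:squeezed} belongs to the tensor product of this ground state with a squeezed state in the mode $u$, and
\[
q_{h,k}(\gamma_\zeta,\alpha_\zeta)=\lambda+\big(\zeta-\sqrt{\zeta(\zeta+1)}\big)(u,ku)\le\lambda-\frac12(u,ku)+\frac{(u,ku)}{8\zeta}.
\]
For the lower bound put $y=a(u)+a^*(u)$. Then
\[
\bH(h,k)+\tfrac12(u,ku)=\bH_++y\big(a(Qku)+a^*(Qku)\big)+\tfrac12(u,ku)y^2.
\]
Since $y$ commutes with all operators on $\F(Q\h)$, we may treat it as a real number. Let $f\in Q\h$ be the real solution of $Q(h+2k)f=-yQku$. The coherent shift $a_x\mapsto a_x+f(x)$ removes the linear term and transforms the right side into
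\[
\bH_++(f,hf)+\tfrac12\big(yu+2f,k(yu+2f)\big)\ge\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:agmon}]
The function $f=\exp\sqrt{\delta_1(1+\min\{|x_N|,L\})}$ is bounded and Lipschitz, with $|\nabla f|^2\le\frac14\delta_1f^2/(1+|x_N|)$. The identity $(f\Psi,Hf\Psi)=\int|\nabla f|^2|\Psi|^2$ and the hypothesis give
\[
\frac{3\delta_1}4\int\frac{f^2|\Psi|^2}{1+|x_N|}\le C_1\exp\big(2\sqrt{\delta_1(1+r_1)}\big).
\]
The claim follows by letting $L\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag82} S. Agmon, {\it Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{Ba91} V. Bach, Ionization energies of bosonic Coulomb systems, Lett. Math. Phys. 21 (1991), 139--149.

\bibitem{Ba84} B. Baumgartner, On Thomas--Fermi--von Weizs\"acker and Hartree energies as functions of the degree of ionisation, J. Phys. A 17 (1984), 1593--1602.

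\bibitem{BFLS14} J. Bellazzini, R. L. Frank, E. H. Lieb and R. Seiringer, Existence of ground states for negative ions at the binding threshold, Rev. Math. Phys. 26 (2014), 1350021.

\bibitem{BBL81} R. Benguria, H. Brezis and E. H. Lieb, The Thomas--Fermi--von Weizs\"acker theory of atoms and molecules, Commun. Math. Phys. 79 (1981), 167--180.

\bibitem{BL83} R. Benguria and E. H. Lieb, Proof of the stability of highly negative ions in the absence of the Pauli principle, Phys. Rev. Lett. 50 (1983), 1771--1774.

\bibitem{BLMP24} L. Bo{\ss}mann, N. Leopold, D. Mitrouskas and S. Petrat, A note on the binding energy for bosons in the mean-field limit, J. Stat. Phys. 191 (2024), 48.

\bibitem{BPS21} L. Bo{\ss}mann, S. Petrat and R. Seiringer, Asymptotic expansion of low-energy excitations for weakly interacting bosons, Forum Math. Sigma 9 (2021), e28.

\bibitem{DLN24} S. Di Marino, M. Lewin and L. Nenna, The ground state energy is not always convex in the number of electrons, arXiv:2409.08632.

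\bibitem{Dy56} F. J. Dyson, General theory of spin-wave interactions, Phys. Rev. 102 (1956), 1217--1230.

\bibitem{GS13} P. Grech and R. Seiringer, The excitation spectrum for weakly interacting bosons in a trap, Commun. Math. Phys. 322 (2013), 559--591.

\bibitem{Gr12} D. K. Gridnev, Bound states at threshold resulting from Coulomb repulsion, J. Math. Phys. 53 (2012), 102108.

\bibitem{HO77} M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules, Phys. Rev. A 16 (1977), 1782--1785.

\bibitem{HJL19} D. Hundertmark, M. Jex and M. Lange, Quantum systems at the brink: helium-type systems, arXiv:1908.04883.

\bibitem{LNSS15} M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, Bogoliubov spectrum of interacting Bose gases, Comm. Pure Appl. Math. 68 (2015), 413--471.

\bibitem{Li81} E. H. Lieb, Thomas--Fermi and related theories of atoms and molecules, Rev. Mod. Phys. 53 (1981), 603--641.

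\bibitem{Li84} E. H. Lieb, Bound on the maximum negative ionization of atoms and molecules, Phys. Rev. A 29 (1984), 3018--3028.

\bibitem{LO81} E. H. Lieb and S. Oxford, Improved lower bound on the indirect Coulomb energy, Int. J. Quantum Chem. 19 (1981), 427--439.

\bibitem{LS10} E. H. Lieb and R. Seiringer, {\it The stability of matter in quantum mechanics}, Cambridge University Press, 2010.

\bibitem{Na11} P. T. Nam, Bogoliubov theory and bosonic atoms, arXiv:1109.2875.

\bibitem{Na22} P. T. Nam, The ionization problem in quantum mechanics, arXiv:2206.15393.

\bibitem{NNRT22} P. T. Nam, M. Napi\'orkowski, J. Ricaud and A. Triay, Optimal rate of condensation for trapped bosons in the Gross--Pitaevskii regime, Anal. PDE 15 (2022), 1585--1616.

\bibitem{NNS16} P. T. Nam, M. Napi\'orkowski and J. P. Solovej, Diagonalization of bosonic quadratic Hamiltonians by Bogoliubov transformations, J. Funct. Anal. 270 (2016), 4340--4368.

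\bibitem{OA26} OpenAI, Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms, preprint (2026), github.com/openai/math.

\bibitem{So90} J. P. Solovej, Asymptotics for bosonic atoms, Lett. Math. Phys. 20 (1990), 165--172.

\end{thebibliography}

\end{document}
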